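\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,anysize}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}

\title{Vanishing Chern numbers and the geometric genus.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The limits of the integrals of Chern forms over the Milnor fibre of an isolated singularity are indices
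of collections of 1-forms. For an $n$-dimensional Gorenstein isolated singularity, the index $e$
corresponding to $c_1^n$ is defined even if there is no smoothing. We prove that the geometric genus of
every such singularity satisfies $(n+1)!\,p_g\le 8e$. Up to an absolute constant, this extends the Durfee
inequality from hypersurfaces to Gorenstein singularities of arbitrary dimension and codimension.
In every dimension the bound is optimal up to the factor $8$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The Chern numbers of a compact complex manifold count singular points of collections of 1-forms:
see \cite{EG}. Gorsky and Gusein-Zade \cite{GGZ} used generic collections to attach an integer to an
$n$-dimensional isolated singularity and a partition of $n$. They regarded these integers as vanishing
Chern numbers and conjectured that they are related to integrals of Chern forms over the Milnor fibre.
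The model is the formula of Langevin \cite{Langevin}: the total curvature of the Milnor fibre of a
hypersurface tends to $\mu+\mu'$, the sum of the Milnor numbers of the singularity and of its generic
hyperplane section.

On a compact manifold the Chern numbers determine the arithmetic genus. The local counterpart of the
latter is the geometric genus $p_g$, and the basic question about it is the Durfee inequality
$(n+1)!\,p_g\le\mu$, proposed for surfaces in \cite{Durfee}. For hypersurfaces this inequality was recently
proved: see Liu, Yau and Zhang \cite{LYZ}, and the references there to the case of surfaces and to the
work of Du. In higher codimension it is false. Kerner and N\'emethi \cite{KN1,KN2} found complete
intersections with $\mu/p_g$ arbitrarily close to $2^n$. Bounds for surfaces of higher codimension were
obtained in \cite{KoN,Enokizono}. We do not know of an earlier bound of factorial order for general
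Gorenstein singularities of higher dimension.

For a hypersurface all the vanishing Chern numbers are equal to $\mu+\mu'$. Hence the hypersurface case
does not show which of them should bound the genus in general. Our main result is that $c_1^n$ does so.
For a Gorenstein isolated singularity $(X,0)$ the corresponding index $e(X,0)$ can be defined without a
smoothing, and we prove (Theorem~\ref{th:main}) that
$$
(n+1)!\;p_g(X,0)\le 8\,e(X,0)
$$
for all $n\ge2$, with no condition on the embedding dimension. The constant $8$ cannot be replaced by a
number less than $1$. We do not know its best value. As in \cite{LYZ}, we reduce modulo a large prime and
use the Cartier operator. The argument of \cite{LYZ} applies differential operators to a pole along the
hypersurface. Here there is no equation to differentiate, and we use instead a generic projection and
the relative canonical model.

We first settle the question of \cite{GGZ}. The integral formula holds for all Chern numbers and all
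smoothings (Theorem~\ref{th:langevin}). For complete intersections the integrals are equal to the
homological indices, provided that the tensor product in the definition of the latter is the derived one.
With the ordinary tensor product this fails already for a quadratic cone.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing Chern numbers.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let ${\bf k}=(k_1,\ldots,k_s)$ be a sequence of positive integers with sum $n$. A collection of type
${\bf k}$ consists of 1-forms $\omega^{(i)}_j$, $1\le i\le s$, $1\le j\le n-k_i+1$. A point of an
$n$-dimensional manifold is singular for the collection if each of the $s$ groups of forms is linearly
dependent there. The index of an isolated singular point is the local intersection number with the
product of the corresponding determinantal varieties \cite{EG}. We call a collection on $\C^N$
{\em constant} if all its forms have constant coefficients.

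Let $(X,0)\subset(\C^N,0)$ be a reduced germ of pure dimension $n$ with an isolated singular point.
Let $t:(\CX,0)\to(\C,0)$, $\CX\subset\C^N\times\C$, be a smoothing of it, with fibres $X_t$.
The Euclidean metric defines Chern forms $c_k(T^*X_t)$. We denote by $B_\varepsilon$ the ball of radius
$\varepsilon$ in $\C^N$.

\begin{theorem}\label{th:langevin}
The limit
$$
c_{\bf k}(\CX)=\lim_{\varepsilon\to0}\,\lim_{t\to0}\int_{X_t\cap B_\varepsilon}
c_{k_1}(T^*X_t)\wedge\ldots\wedge c_{k_s}(T^*X_t)
$$
exists. It is equal to the sum of the indices of the singular points of a generic constant collection of
type ${\bf k}$ on $X_t\cap B_\varepsilon$, $0<|t|\ll\varepsilon\ll1$.
\end{theorem}

\begin{proof}
We use the Gauss map, as in \cite{Langevin,Griffiths}. Let $G$ be the Grassmannian of $n$-planes in $\C^N$
and let $S$ be its tautological Hermitian bundle. The integrand is the pull-back of
$\eta=\bigwedge_i c_{k_i}(S^*)$ under the Gauss map of $X_t$. Let $\widehat{\CX}\subset\CX\times G$ be the
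closure of the graph of the fibrewise Gauss map over $\CX\setminus\{0\}$. The divisor of $t$ on it is
$\widehat X+D$, where $\widehat X$ is the Nash transform of $X$ and $D$ is an effective $n$-cycle in
$\{0\}\times G$. By the Poincar\'e--Lelong formula the fibres $\widehat X_t$ converge to $\widehat X+D$
as positive currents. The fibre of $\widehat X$ over the origin has dimension less than $n$, so the integral
of $\eta$ over the part of $\widehat X$ above $B_\varepsilon$ tends to zero. Hence the limit exists and
equals $\int_D\eta$.

The planes on which the $i$th group of a constant collection is dependent form a Schubert variety dual to
$c_{k_i}(S^*)$. Let $\Sigma$ be the intersection of these $s$ varieties. By Kleiman's transversality theorem
\cite{Kleiman}, for a generic collection $\Sigma$ is dual to $\eta$, meets $D$ properly, and misses the image
of the part of $\widehat X$ above $B_\varepsilon$. The intersection number of $\widehat X_t$ with
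$B_\varepsilon\times\Sigma$ is independent of small $t$. For $t\ne0$ it is the sum of the indices, and for
$t=0$ it is $\int_D\eta$.
\end{proof}

We call $c_{\bf k}(\CX)$ the {\em vanishing Chern numbers} of the smoothing. For a hypersurface $G$ is a
projective space and $c_k(S^*)=c_1(S^*)^k$. In this case all of them are equal to $\mu+\mu'$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of complete intersections.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In \cite[Section 4]{GGZ} the $i$th group of a holomorphic collection defines a complex
$$
\CC^{(i)}=\left[\Omega^n_{X,0}\leftarrow\Omega^{k_i-1}_{X,0}\leftarrow
\Omega^{k_i-2}_{X,0}\otimes\C^{n-k_i+1}\leftarrow\cdots\leftarrow
\CO_{X,0}\otimes S^{k_i-1}\C^{n-k_i+1}\right],
$$
whose differentials are given by exterior products with the forms of the group. The homological index is
defined there as the Euler characteristic of $\bigotimes_i\CC^{(i)}$. If $(X,0)$ is an isolated complete
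intersection singularity, one also has the GSV-index \cite{EG}. It is the sum of the indices of the
collection on the Milnor fibre.

\begin{proposition}\label{prop:derived}
For a holomorphic collection with an isolated singular point on an isolated complete intersection
singularity, the Euler characteristic of the derived tensor product
$\CC^{(1)}\otimes^{L}\cdots\otimes^{L}\CC^{(s)}$ is equal to the GSV-index. For a generic constant
collection it is therefore equal to the integral $c_{\bf k}(\CX)$.
\end{proposition}

\begin{proof}
For $j\le n$ the module $\Omega^j_{X,0}$ has a finite free resolution with terms
$\CO_{X,0}\otimes\wedge^{j-l}\C^N\otimes S^l\C^{N-n}$, built from the Jacobian matrix
\cite[Section 5.2]{GGZ}. The same formulas define a complex over $\CO_{\CX,0}$. Since its restriction to
$t=0$ is a resolution, it resolves $\Omega^j_{\CX/\C}$, and this module is flat over $\C\{t\}$.
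So the relative versions of the $\CC^{(i)}$ have finite free resolutions which restrict to resolutions on all
fibres. The tensor product of these resolutions is a finite free complex whose homology has support
finite over the $t$-axis. By \cite{GGM} its total Euler characteristic is the same on all fibres. For $t=0$
we get the derived tensor product in the statement. On a smooth fibre all the terms of the $\CC^{(i)}$ are
locally free, and the Euler characteristic at a point is the usual index \cite[Section 4]{GGZ}.
\end{proof}

The next example shows that the derived product is needed, both for the integral formula and for the
comparison with the GSV-index stated in \cite[Section 5]{GGZ}.

\begin{example}
Let $f=x^2+y^2+z^2$, $R=\CO_{\C^3,0}/(f)$, ${\bf k}=(1,1)$, and let $\fn$ be the maximal ideal of
$\CO_{\C^3,0}$. The relations defining $\Omega^2=\Omega^2_{X,0}$ are the Koszul relations of $x,y,z$, so
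$\Omega^2\simeq\fn/f\fn$. For a generic constant collection the natural map $\Omega^2\to R$ induces a morphism
from the ordinary tensor product
$$
\left[\Omega^2\otimes_R\Omega^2\leftarrow\Omega^2\oplus\Omega^2\leftarrow R\right]
$$
to the Koszul complex of two generic linear functions. The Euler characteristic of the latter is $2$, which
is the GSV-index. The map $\Omega^2\to R$ has one-dimensional kernel and cokernel. The exact sequence
$0\to\wedge^2\C^3\to\fn\otimes\fn\to\fn^2\to0$ stays exact modulo $f$. Hence the map
$\Omega^2\otimes_R\Omega^2\to R$ has kernel of dimension $3+\dim (f)/f\fn^2=7$ and cokernel of dimension $4$.
The Euler characteristic of the ordinary tensor product is thus $2+(7-4)=5$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of Gorenstein singularities.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
From now on $(X,0)\subset(\C^N,0)$ is a Gorenstein isolated singularity of dimension $n\ge2$. It is normal.
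Let $\nu$ be a generator of its dualizing module. The quotients $\beta/\nu$, $\beta\in\Omega^n_{X,0}$, form an
ideal $J$ of finite colength. Its blow-up is the Nash transform. A collection of type $(1,\ldots,1)$ defines
$n$ elements $\Delta_i=\omega^{(i)}_1\wedge\ldots\wedge\omega^{(i)}_n/\nu$ of $J$.

\begin{definition}
For a generic constant collection we put
$$
e(X,0)=\dim_{\C}\CO_{X,0}/\langle\Delta_1,\ldots,\Delta_n\rangle .
$$
\end{definition}

This is the homological index of type $(1,\ldots,1)$ with $\Omega^n_{X,0}$ replaced by the dualizing module,
since the complex then becomes the Koszul complex of the $\Delta_i$.

\begin{proposition}\label{prop:e}
The number $e(X,0)$ is the Hilbert--Samuel multiplicity of $J$. For every smoothing one has
$$
e(X,0)=\lim_{\varepsilon\to0}\,\lim_{t\to0}\int_{X_t\cap B_\varepsilon}c_1(T^*X_t)^n .
$$
\end{proposition}

\begin{proof}
By \cite{Kleiman}, $n$ generic Schubert divisors have no common point on the fibre of the Nash transform over
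the origin. So the $\Delta_i$ generate a reduction of $J$. As $X$ is Cohen--Macaulay, its colength is the
multiplicity of $J$. The total space $\CX$ is Gorenstein, so $\nu$ extends to a generator of the relative
dualizing module and the $\Delta_i$ extend to $\CX$. They define a Cohen--Macaulay curve, which is flat over
the $t$-axis. The length of its fibre over $t\ne0$ is the sum of the indices of the collection. Now apply
Theorem~\ref{th:langevin}.
\end{proof}

Let $\pi:Y\to X$ be a resolution and let $\tau$ be the ideal of functions $g$ such that $g\nu$ is regular on
$Y$. The geometric genus $p_g=\dim (R^{n-1}\pi_*\CO_Y)_0$ is equal to the colength of $\tau$ \cite{Yau}.
Clearly $J\subset\tau$, which gives $p_g\le e(X,0)$.

\begin{theorem}\label{th:main}
For every Gorenstein isolated singularity of dimension $n\ge2$ one has
$$
(n+1)!\;p_g(X,0)\le 8\left(1-\left(\tfrac34\right)^{n+1}\right)e(X,0).
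$$
\end{theorem}

The proof is a dimension count in characteristic $p\gg0$. We multiply the $p$th powers of a basis of
$\CO_{X,0}/\tau$ by polynomials in $n+1$ generic linear functions, and impose vanishing conditions on the
first $p/4$ derivatives in one of the variables. In Section~\ref{sec:isotropic} we find a space of such
expressions, of dimension about $p_g\,p^{n+1}/8$, in which only zero satisfies the conditions.
In Section~\ref{sec:conditions} we show that the number of independent conditions is at most about
$e(X,0)\,p^{n+1}/(n+1)!$.

\subsection{The canonical model and a derivation}\label{sec:model}

We assume that $p_g>0$, so that $J$ is a proper ideal. An isolated singularity is algebraic
\cite[Theorem 3.8]{Artin}. So we may take $X=\Spec R\subset\C^N$ irreducible and smooth outside the origin,
with $\nu$ a global generator of the dualizing sheaf.

By \cite[Theorem 1.2]{BCHM} there is a relative canonical model $X'\to X$. This is a projective birational
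morphism which is an isomorphism over $X\setminus\{0\}$, such that $X'$ has canonical singularities and
$K_{X'}$ is relatively ample. Let $X''$ be the normalized blow-up of $J\CO_{X'}$. Choose a projective
resolution $Y\to X''$ which is an isomorphism over $X\setminus\{0\}$. Then $J\CO_Y=\CO_Y(-W)$, where $W$ is an
effective divisor with support $E=\pi^{-1}(0)$. We index the components $E_v$ of $E$ by their valuations $v$.
We say that $v$ {\em appears} on $X'$ or on $X''$ if $E_v$ is not contracted there.

The divisor of $\nu$ on $X'$ is $\Q$-Cartier. Let $-A$ be its pull-back to $Y$. Then $A$ is an effective
$\Q$-divisor supported on $E$. We fix $q\ge1$ such that $qK_{X'}$ is Cartier and globally generated.
The coefficients of $W$ and $A$ are denoted by $W_v$ and $A_v$. Since $X'$ has canonical singularities,
an $n$-form is regular on $Y$ if and only if it is regular in codimension one on $X'$. Therefore
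\begin{equation}\label{eq:tau}
\tau=\{g\in R:\ v(g)\ge A_v\ \text{for all $v$ appearing on $X'$}\},\qquad\text{and}\qquad W\ge A .
\end{equation}
For rational $\alpha,\beta\ge0$ let
$$
I(\alpha,\beta)=\{g\in R:\ v(g)\ge\alpha W_v+\beta A_v\ \text{for all $v$}\}.
$$
Both $W$ and $A$ are pull-backs of $\Q$-Cartier divisors on the normal variety $X''$. So it is enough to check
these inequalities for the valuations appearing on $X''$.

Let $y,z_1,\ldots,z_n$ be generic linear functions on $\C^N$. Define a derivation $\vartheta$ of $R$ and two
elements of $J$ by
$$
\vartheta(g)\,\nu=dg\wedge dz_2\wedge\ldots\wedge dz_n,\qquad
\Delta=\vartheta(z_1),\qquad \Delta'=\vartheta(y).
$$
We write $\delta$ and $\delta'$ for $\Delta$ and $\Delta'$ regarded as sections of $\CO_Y(-W)$. The Gauss map
extends to a morphism $Y\to G$, and the zero sets of $\delta,\delta'$ are the preimages of a general translate
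of a pair of distinct Schubert divisors. By \cite{Kleiman},
\begin{equation}\label{eq:generic}
\begin{gathered}
\text{neither $\delta$ nor $\delta'$ vanishes identically on any $E_v$,}\\
\text{and their common zero set in $E_v$ is empty or of codimension $2$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:pole}
If $v$ appears on $X''$, then $v(\vartheta g)\ge v(g)-W_v+2A_v$ for every rational function $g$.
Consequently $\vartheta\, I(\alpha,\beta)\subset I(\alpha-1,\beta+2)$ for $\alpha\ge1$.
\end{lemma}

\begin{proof}
Suppose first that $v$ appears on $X'$. Then $\nu$ has order $-A_v$ along $E_v$. The form
$\frac{dg}{g}\wedge\frac{dz_2}{z_2}\wedge dz_3\wedge\ldots\wedge dz_n$ has at most a simple pole along $E_v$,
and $v(z_2)\ge1$. So $(\vartheta g/g)\,\nu$ is regular along $E_v$, and
$v(\vartheta g/g)\ge A_v\ge 2A_v-W_v$.

Now suppose that the centre $\xi$ of $v$ on $X'$ has codimension at least two. We pass to the index one cover
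at $\xi$. Let $h$ be a rational function with $\dv(h)=-q\dv(\nu)$ near $\xi$ and let $\gamma$ be a $q$th root
of $h$. Let $\CO'$ be the integral closure of $\CO_{X',\xi}$ in $\C(X)(\gamma)$. This extension is unramified in
codimension one, and $\gamma\nu$ has neither zeros nor poles in codimension one on $\Spec\CO'$.
Extend $\vartheta$ and $v$ to $\C(X)(\gamma)$, so that $v(\gamma)=A_v$. Exterior products of differentials of
elements of $\CO'$ are regular in codimension one. Hence $\vartheta(\CO')\subset\gamma\CO'$ and
$J\subset\gamma\CO'$.

Write generators of $J$ as $\gamma h_0,\ldots,\gamma h_r$ with $h_i\in\CO'$ and
$v(h_i)\ge v(h_0)=W_v-A_v$. As $v$ appears on the normalized blow-up of $J\CO_{X'}$, its residue field is
algebraic over the field generated by the residues of $\CO'$ and of the $h_i/h_0$. It follows that $v(h_0)>0$,
since otherwise $\xi$ would have codimension one. Therefore the module of logarithmic differentials of the
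valuation ring of $v$ is generated by
$$
dh_0/h_0,\qquad d(h_i/h_0),\qquad dh'\quad(h'\in\CO').
$$
The value of $\vartheta$ on each of these forms has valuation at least $A_v-v(h_0)=2A_v-W_v$. The form $dg/g$
belongs to this module, and the inequality follows.
\end{proof}

\subsection{Reduction modulo $p$}\label{sec:reduction}

Choose $g_1,\ldots,g_{p_g}\in R$ which give a basis of $R/\tau$. All the data above are defined over a finitely
generated subring $\Lambda\subset\C$. After inverting one element of $\Lambda$, the following properties hold
on every geometric fibre.
\begin{itemize}
\item The varieties $X$ and $X''$ are normal, $Y$ is smooth, and the $E_v$ are distinct prime divisors.
The same ones appear on $X''$, and $W$ and $A$ are pulled back from $X''$.
\item The divisors of $J$ and $\nu$ on $Y$ are unchanged, and \eqref{eq:generic} holds.
\item The $g_i$ are linearly independent modulo the ideal $\tau$ given by the inequalities in \eqref{eq:tau}.
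\item Lemma~\ref{lem:pole} holds. Indeed, its first assertion only bounds the order of $\vartheta$, as a
logarithmic vector field, at the generic points of finitely many divisors.
\end{itemize}
For every large prime $p$ we choose such a fibre over an algebraically closed field $k$ of characteristic $p$,
and we keep the same notation for it. The numbers $p_g$ and $e=e(X,0)$ always refer to characteristic zero.
For $0\le m\le p/4$ put
$$
D_m=(p-3m)W+\lceil 2mA\rceil,\qquad \CQ_m=\CO_Y(*E)/\CO_Y(-D_m),
$$
where $\CO_Y(*E)$ is the sheaf of functions with poles of any order along $E$.

\begin{lemma}\label{lem:h0}
After a further localization of $\Lambda$, there is a constant $C$ independent of $p$ and $m$ such that
$$
\dim H^0(Y,\CQ_m)\le \frac{e}{n!}\,(p-m)^n+Cp^{n-1}.
$$
\end{lemma}

\begin{proof}
By normality $H^0(Y,\CO_Y(*E))=R$. Since $W\ge A$, the ideal $H^0(Y,\CO_Y(-D_m))$ contains $J^{p-m}$. Hence
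$$
\dim H^0(Y,\CQ_m)\le\dim R/J^{p-m}+\dim H^1(Y,\CO_Y(-D_m)).
$$
Over $\Lambda$, let $\fa\subset R$ be an ideal with $\fa\CO_Y=\CO_Y(-qA)$. Each $D_m$ has the form
$aW+bqA+\lceil cA\rceil$ with integers $a,b\ge0$, $a+b\le p$, $0\le c<q$. For fixed $i$ and $c$ the module
$$
\bigoplus_{a,b\ge0}H^i\bigl(Y,\CO_Y(-aW-bqA-\lceil cA\rceil)\bigr)
$$
is finitely generated over the Rees algebra $\bigoplus_{a,b}J^a\fa^b$. By generic freeness, one localization
makes these finitely many modules, and also $\bigoplus_a J^a/J^{a+1}$, flat over $\Lambda$. They then commute
with base change, so both dimensions above may be computed in characteristic zero.

There $\dim R/J^a=ea^n/n!+O(a^{n-1})$ by Proposition~\ref{prop:e}. For $i=1$ the displayed module is annihilated
by a power of the maximal ideal of the origin. The ideal $J^a\fa^b$ has $O((a+b)^{n-1})$ generators at the origin.
Hence the component of bidegree $(a,b)$ of this module has dimension $O((a+b)^{n-1})$.
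\end{proof}

\subsection{An isotropic subspace}\label{sec:isotropic}

Let $P$ be the space of polynomials in $z_1,\ldots,z_n$ over $k$ of degree less than $p$ in each variable.
Its dimension is $p^n$.

\begin{lemma}\label{lem:half}
There is a subspace $P_0\subset P$ of dimension at least $p^n/2$ with the following property.
If $\varphi_1,\ldots,\varphi_{p_g}\in P_0$ and $\sum_i g_i^p\varphi_i\in I(p/2,p/2)$, then all the $\varphi_i$
are zero.
\end{lemma}

\begin{proof}
Let $K$ be the function field of $X$ and let $dz=dz_1\wedge\ldots\wedge dz_n=\Delta\nu$. Since $\Delta\ne0$,
the monomials $z^\alpha$ in $P$ form a basis of $K$ over $K^p$. For $h\in K$ let $T(h)^p$ be the coefficient of
$(z_1\cdots z_n)^{p-1}$ in $h$. The map $h\,dz\mapsto T(h)\,dz$ is the Cartier operator. It preserves the
regular $n$-forms on any open subset of $Y$ \cite[Section 1.3]{BK}.

Fix $v$ appearing on $X'$. Let $\CO_v$ be its valuation ring, $\kappa$ its residue field and $\varpi$ a
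uniformizer. By \eqref{eq:generic} the form $dz$ vanishes along $E_v$ to order $b=W_v-A_v$. Put
$$
B=\bigoplus_\alpha\CO_v^p\,z^\alpha,\qquad \overline B=B/\varpi^pB=\kappa^p\otimes_kP .
$$
The formula $(x,x')\mapsto T(xx')^p$ defines a symmetric bilinear form on $\overline B$ over $\kappa^p$.
It is nondegenerate, since it pairs $z^\alpha$ with $(z_1\cdots z_n)^{p-1}/z^\alpha$ and with no other monomial.

Let $U_v\subset\overline B$ be the image of $\{x\in B: v(x)\ge p(b/2+1)\}$. If $x,x'$ belong to this set, then
$xx'=\varpi^{p(b+2)}h$ with $h\in\CO_v$. So $T(xx')\,dz=\varpi^{b+2}\,T(h)\,dz$ vanishes to order at least
$b+2$, and $T(xx')$ is divisible by $\varpi$. Thus $U_v$ is isotropic, and $\dim U_v\le p^n/2$.

The $k$-points of a Grassmannian remain dense after any field extension, and there are only finitely many $v$.
So there is $P_0\subset P$ of dimension $\lceil p^n/2\rceil$ such that $(\kappa^p\otimes P_0)\cap U_v=0$ for all
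$v$ appearing on $X'$.

Let $\varphi_i=\sum_\alpha\lambda_{i\alpha}^pz^\alpha$, $\lambda_{i\alpha}\in k$, be as in the statement.
Put $f_\alpha=\sum_i\lambda_{i\alpha}g_i$ and
$$
w=\sum_ig_i^p\varphi_i=\sum_\alpha f_\alpha^pz^\alpha .
$$
Suppose that some $\varphi_i$ is not zero. Then some $f_\alpha$ is not in $\tau$, so
$l=\min_\alpha v(f_\alpha)\le A_v-1$ for some $v$ appearing on $X'$. (For such $v$ the number $A_v$ is an integer.)
The element $x=\varpi^{-pl}w$ lies in $B$, and its image is a nonzero vector of $\kappa^p\otimes P_0$.
On the other hand,
$$
v(x)\ge \tfrac p2(W_v+A_v)-p(A_v-1)=p\,(b/2+1).
$$
So this vector lies in $U_v$, a contradiction.
\end{proof}

Put $j=\lfloor p/4\rfloor$ and $I_m=I(p-2m,2m)$ for $0\le m\le j$. Let $V$ be the space of tuples
$\varphi=(\varphi_1,\ldots,\varphi_{p_g})$ of polynomials in the variables $y,z_1,\ldots,z_n$ with
$\varphi_i\in\bigoplus_{l=0}^{j}y^lP_0$. For $\varphi\in V$ and $a,b\ge0$ define
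$$
u_{a,b}(\varphi)=\sum_i g_i^p\,
\frac{\partial^{\,a+b}\varphi_i}{\partial y^a\,\partial z_1^b}\ \in R .
$$
Here the polynomials are first differentiated and then restricted to $X$. The map $u_{a,b}$ is $k$-linear.

\begin{corollary}\label{cor:injective}
If $\varphi\in V$ and $u_{m,0}(\varphi)\in I_m$ for $0\le m\le j$, then $\varphi=0$.
\end{corollary}

\begin{proof}
Since $W\ge A$ and $2m\le p/2$, one has $I_m\subset I(p/2,p/2)$. Write $\varphi_i=\sum_ly^l\varphi_{il}$ with
$\varphi_{il}\in P_0$, and put $w_l=\sum_ig_i^p\varphi_{il}$. Then
$$
u_{m,0}=\sum_{l=m}^{j}\frac{l!}{(l-m)!}\,y^{l-m}w_l .
$$
As $m!\ne0$ in $k$, descending induction on $m$ gives $w_m\in I(p/2,p/2)$ for all $m$.
Now apply Lemma~\ref{lem:half}.
\end{proof}

\subsection{The number of conditions}\label{sec:conditions}

For $0\le m\le j+1$ let
$$
V_m=\{\varphi\in V:\ u_{a,b}(\varphi)\in I_{a+b}\ \text{whenever}\ a+b<m\}.
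$$
Then $V_0=V$, and $V_{j+1}=0$ by Corollary~\ref{cor:injective}.

\begin{lemma}\label{lem:step}
For $0\le m\le j$ the space $V_m/V_{m+1}$ embeds into $H^0(Y,\CQ_m)$.
\end{lemma}

\begin{proof}
Let $\varphi\in V_m$. For $a+b=m$ denote by $\bar u_{a,b}$ the class of $u_{a,b}(\varphi)$ in the sheaf
$$
\CQ_m(-mW)=\CO_Y(*E)/\CO_Y\bigl(-(p-2m)W-\lceil 2mA\rceil\bigr).
$$
This class is zero exactly when $u_{a,b}\in I_m$. For $m=0$ the required embedding is
$\varphi\mapsto\bar u_{0,0}$.

Let $m\ge1$. The derivation $\vartheta$ annihilates $z_2,\ldots,z_n$ and all $p$th powers. Therefore
$$
\vartheta(u_{a,b})=\Delta'\,u_{a+1,b}+\Delta\,u_{a,b+1}.
$$
If $a+b=m-1$, then $u_{a,b}\in I(p-2m+2,\,2m-2)$. By Lemma~\ref{lem:pole} the left hand side lies in
$I(p-2m+1,\,2m)$. This means that
\begin{equation}\label{eq:relation}
\delta'\,\bar u_{a+1,b}+\delta\,\bar u_{a,b+1}=0\quad\text{in}\quad \CQ_m(-(m+1)W).
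\end{equation}
Combining these $m$ relations we get $(\delta')^m\,\bar u_{m,0}=(-\delta)^m\,\bar u_{0,m}$.

The sheaf $\CQ_m$ is an increasing union of line bundles on effective divisors supported on $E$. These divisors
are Cohen--Macaulay because $Y$ is smooth. By \eqref{eq:generic}, in any local trivialization of $\CO_Y(W)$,
multiplication by $\delta$ is injective on $\CQ_m$, and multiplication by $\delta'$ is injective on
$\CQ_m/\delta^m\CQ_m$. It follows that locally $\bar u_{m,0}=\delta^m\sigma$ for a unique section $\sigma$ of
$\CQ_m$. By uniqueness $\sigma$ is a global section and depends linearly on $\varphi$.

If $\sigma=0$, then $\bar u_{m,0}=0$. By \eqref{eq:relation} and the injectivity of $\delta$, all the
$\bar u_{a,b}$ with $a+b=m$ then vanish, that is, $\varphi\in V_{m+1}$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:step} and~\ref{lem:h0},
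$$
p_g\,(j+1)\,\frac{p^n}{2}\le\dim V=\sum_{m=0}^{j}\dim V_m/V_{m+1}
\le\frac{e}{n!}\sum_{m=0}^{j}(p-m)^n+Cp^{n}.
$$
Divide by $p^{n+1}$ and let $p\to\infty$. Since $j/p\to1/4$, we obtain
$$
\frac{p_g}{8}\le\frac{e}{n!}\int_0^{1/4}(1-x)^n\,dx
=\frac{e}{(n+1)!}\left(1-\left(\tfrac34\right)^{n+1}\right).
$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Projective varieties and the best constant.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Theorem~\ref{th:main} bounds the total geometric genus of the singular points of a projective variety,
and in particular the number of its non-rational singular points.

\begin{corollary}\label{cor:global}
Let $X\subset\PP^N$ be a Gorenstein projective variety of dimension $n\ge2$ with isolated singular points,
and let $H$ be the hyperplane class. Then
$$
\sum_{x\in X}p_g(X,x)\le\frac{8}{(n+1)!}\,\bigl(K_X+(n+1)H\bigr)^n .
$$
\end{corollary}

\begin{proof}
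The Pl\"ucker coordinates of the projective tangent space are sections of $L=\CO_X(K_X+(n+1)H)$.
They generate the subsheaf $J\cdot L$. So the pull-back of $L$ to the blow-up of $J$, twisted by the ideal of
the exceptional divisor, is globally generated. Its self-intersection number $L^n-\sum_xe(X,x)$ is therefore
non-negative. Now apply Theorem~\ref{th:main} at each singular point.
\end{proof}

For the cone over a smooth hypersurface of degree $d$ in $\PP^n$ one has $p_g=\binom{d}{n+1}$ and
$e=d(d-1)^n$. For its projective closure $(K_X+(n+1)H)^n$ is also $d(d-1)^n$. The ratio $(n+1)!\,p_g/e$ tends
to $1$ as $d\to\infty$. Thus, in every dimension, both Theorem~\ref{th:main} and Corollary~\ref{cor:global}
are optimal up to a factor less than $8$.

The choice of the Chern number matters. For a complete intersection the top vanishing Chern number is
$\mu+\mu'$. Consider cones defined by $r$ generic equations of degree $d$. As first $d$ and then $r$ tends to
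infinity, the ratio $(\mu+\mu')/p_g$ tends to $2^n$ \cite{KN1,KN2}. Hence no inequality
$(n+1)!\,p_g\le C(\mu+\mu')$ holds with an absolute constant $C$.

In the proof above a factor $2$ is lost in Lemma~\ref{lem:half}, and a factor $4$ is lost by using only
derivatives of order at most $p/4$. We expect that neither loss is necessary, so that
$(n+1)!\,p_g\le e(X,0)$ for all Gorenstein isolated singularities. This remains a conjecture.

\end{document}
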